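\documentclass[10pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\js}[2]{\big(\tfrac{#1}{#2}\big)}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title{A secondary term in the count of dihedral quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the number of quartic fields with Galois group $D_4$ and absolute discriminant at most $X$ has, after its main term $CX$, a secondary term $X^{1/2}P(\log X)$. The polynomial $P$ is quadratic, with an explicit negative leading coefficient. The best earlier error term was $O(X^{5/8+\eps})$. For the fields of negative discriminant, the secondary term has order $X^{1/2}\log X$.
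\end{abstract}

\tableofcontents

\section{Introduction}

{\bf Statement of the main results.} Let $\cN(X)$ be the number of isomorphism classes of quartic fields of absolute discriminant at most $X$ whose Galois closure has group $D_4$, the dihedral group of order eight. Let $\cN^-(X)$ count those of negative discriminant, that is, of signature $(2,1)$. By \cite{CDO1,Coh} we have $\cN(X)\sim CX$ and $\cN^-(X)\sim C^-X$, with
\[
C=\frac12\sum_{[k:\Q]=2}\frac{2^{-r_2(k)}\operatorname{Res}_{s=1}\zeta_k(s)}{D_k^2\,\zeta_k(2)},\qquad
C^-=\frac14\sum_{\substack{[k:\Q]=2\\ k\ \mathrm{real}}}\frac{\operatorname{Res}_{s=1}\zeta_k(s)}{D_k^2\,\zeta_k(2)}.
\]
We determine the true size of the error in these formulas. Put
\[
\SG=\prod_p\Big(1+\frac3p\Big)\Big(1-\frac1p\Big)^3 .
\]

\begin{thm}\label{A} --- There are constants $b_1,b_0$ such that, for every $A>0$,
\[
\cN(X)=CX-X^{1/2}\Big(\frac{23}{720}\,\SG\log^2X+b_1\log X+b_0\Big)+O_A\Big(\frac{X^{1/2}}{(\log X)^A}\Big).
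\]
\end{thm}

\begin{thm}\label{B} --- There is a constant $b_0^-$ such that, for every $A>0$,
\[
\cN^-(X)=C^-X-X^{1/2}\Big(\frac{23\pi}{2880}\,\SG\log X+b_0^-\Big)+O_A\Big(\frac{X^{1/2}}{(\log X)^A}\Big).
\]
\end{thm}

Both theorems are unconditional. The implied constants are ineffective, since we use the Siegel--Walfisz theorem. The lower coefficients come from the residue \eqref{P0} and from Appendix \ref{appB}.

The recent preprint \cite{OAI} proves that no Dirichlet $L$-function vanishes in the half-plane $\Re(s)>7/8$. This result is used only in the next theorem.

\begin{thm}\label{C} --- Given the zero-free half-plane of \cite{OAI}, the error terms in Theorems \ref{A} and \ref{B} are $O_\delta(X^{1/2-\delta})$ for every $\delta<1/7000$.
\end{thm}

In particular, the series $\sum|D_L|^{-s}$ over dihedral quartic fields then continues to the left of $\Re(s)=\frac12$, with a triple pole at $s=\frac12$. We have not optimized $\delta$, and we do not separate the totally real fields from the totally complex ones.

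{\bf Relation to previous work.} Baily \cite{Bai} found the order of magnitude of $\cN(X)$. Cohen, Diaz y Diaz and Olivier \cite{CDO1} proved $\cN(X)=CX+O(X^{3/4+\eps})$, and Cohen \cite{Coh} treated the individual signatures; see \cite{CDO2} for a survey with computations. Other base fields are considered in \cite{BFSV}.\footnote{The arXiv version of \cite{BFSV} states that the Lindel\"of hypothesis would reduce the error to $O(X^{1/4+\eps})$. Over $\Q$, Theorem \ref{A} excludes such a bound.} The smallest error term known to us is $O(X^{5/8+\eps})$, due to McGown and Tucker \cite{MT}.

Secondary terms are known for cubic fields \cite{BST,TT}, for smoothed counts of $S_4$-quartic fields \cite{ST}, and for $D_4$-fields ordered by conductor \cite{ASVW,Fri}. Alberts and Bucur \cite{AB} study $D_4$-fields through multiple Dirichlet series. They obtain the error $O(X^{15/22+\eps})$ for the discriminant, and they point out possible secondary terms for some other orderings.

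Our starting point is the formula of \cite{CDO1} for the quadratic extensions of a quadratic field. It leads to two copies of the double Dirichlet series $\sum_dL(s,\chi_d)d^{-w}$ of Goldfeld and Hoffstein \cite{GH}, on the line $w=2s$. The expansion of a sieve condition into twisted multiple Dirichlet series goes back to \cite{DGH}, and Diaconu \cite{Dia} showed how estimates in the sieve parameter can carry such an expansion past a secondary pole. We use that scheme in Section \ref{sieve}, with different estimates. The computation in Section \ref{poles} is a twisted first moment of the kind found in \cite{Jut,You}.

{\bf Overview of the argument.} Apart from the prime $2$, the generating series of towers of two quadratic extensions is
\[
\sum_{(d_1,d_2)=1}\frac{L(s,\chi_{d_1})L(s,\chi_{d_2})}{(d_1d_2)^{2s}\,\zeta(2s)L(2s,\chi_{d_1d_2})}.
\]
We separate $d_1$ from $d_2$ by a M\"obius expansion. Each of the two resulting sums has a double pole at $s=\frac12$, where the polar lines $w=1$ and $s+w=\frac32$ meet. Together with the zero of $1/\zeta(2s)$, this gives a triple pole. Its contribution is only one ninth of that of the towers which are biquadratic fields, and the dihedral fields make up the deficit.

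To count with a sharp cutoff we must also control the series high up on the line $\Re(s)=\frac12$. This requires cancellation in
\[
\sum_{d\asymp U}d^{-1-2it}L(\tfrac12+it,\chi_d)
\]
for all large $|t|$, at least in mean square. There are three ranges.
\begin{itemize}
\item[$*$] If $|t|$ is somewhat smaller than $U$, the cancellation comes from the sum over $d$.
\item[$*$] If $|t|$ is somewhat larger than $U$, it comes from the integral over $t$.
\item[$*$] If $|t|\asymp U$, no functional equation shortens the sum, and the quadratic large sieve just fails to save anything. The same block limits Blomer's subconvexity bound \cite{Blo}. Here we difference in $d$, use the integral over $t$ to link the two remaining variables, and apply Burgess's bound (Lemma \ref{bilinear}).
\end{itemize}

\section{Notation and preliminaries}

We write $s=\sigma+it$, and let $\cS$ be the strip $0.49\le\sigma\le0.51$. The notation $t\sim T$ means $T\le1+|t|<2T$. The numbers $\eps,A>0$ are arbitrary and may change from line to line, and implied constants may depend on them. A star restricts a sum to odd square-free positive integers, and $\tau$ is the divisor function.

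The letter $a$ denotes a square-free integer. We always write $a=cd$, with $c\in\{\pm1,\pm2\}$ and $d$ odd and positive; likewise $a_i=c_id_i$. The \emph{type} of $a$ is $\nu=(c,\,d\bmod8)$. The sixteen types correspond bijectively to the pairs formed by a sign and a class in $\Q_2^\times/\Q_2^{\times2}$. For an integer $b\ne0$ put
\[
L(s,b)=\sum_{n\ \mathrm{odd}}\js bn n^{-s},\qquad \zeta^{(2)}(s)=L(s,1).
\]

Let $D$ be the discriminant of $\Q(\sqrt a)$, and write $|D|=q_\nu d$. Let $\mathfrak a=0$ if $a>0$ and $\mathfrak a=1$ otherwise. The functions
\[
\Gamma_\nu(s)=(q_\nu/\pi)^{s/2}\,\Gamma\big(\tfrac{s+\mathfrak a}2\big)\big(1-\js D2 2^{-s}\big)^{-1},\qquad \gamma_\nu(s)=\Gamma_\nu(1-s)/\Gamma_\nu(s)
\]
depend only on the type. For $a\ne1$, the function $d^{s/2}\Gamma_\nu(s)L(s,a)$ is entire and invariant under $s\mapsto1-s$. Hence, for $s\in\cS$,
\begin{equation}\label{afe}
L(s,a)=\sum_{s'=s,\,1-s}\frac1{2\pi i}\int_{\Re(z)=2}\frac{\Gamma_\nu(z)}{\Gamma_\nu(s)}\,d^{(z-s)/2}L(z,a)\,\frac{e^{u^2}}u\,dz,\qquad u=z-s'.
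\end{equation}
By Stirling's formula,
\begin{equation}\label{stirling}
\Gamma_\nu(z)/\Gamma_\nu(s)\ll|s|^{(\Re(z)-\sigma)/2}e^{|u|}\qquad(\eps\le\Re(z)\le2).
\end{equation}

Fix a smooth non-increasing $\phi$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $V(x)=\phi(x)-\phi(2x)$. The letters $U,U_1,U_2$ run over $1,2,4,\dots$, so that $\sum_UV(d/U)=1$ for $d\ge1$. The Mellin transform $\tilde\phi(z)$ is holomorphic apart from a simple pole of residue $1$ at $z=0$, and it decays rapidly in vertical strips. The function $\tilde V(z)=(1-2^{-z})\tilde\phi(z)$ is entire.

We use three results from the literature.

(i) Heath-Brown's large sieve \cite{HB}: for $W,N\ge1$,
\begin{equation}\label{HB}
\sums_{m\le W}\Big|\sums_{n\le N}\alpha_n\js nm\Big|^2\ll N^\eps(W+N)\sums_{n\le N}|\alpha_n|^2.
\end{equation}
It is proved there with $(WN)^\eps$ in place of $N^\eps$, which suffices for $W\le N^3$. For $W>N^3$, extend the outer sum to all odd $m$ and open the square. Each off-diagonal character sum is $O(N^2)$ by periodicity, and \eqref{HB} follows.

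(ii) Burgess's bound \cite{Bur}: a primitive character of modulus $q>1$ has sum $O(N^{1/2}q^{3/16+\eps})$ over any interval of length at most $N$, where $N\ge1$.

(iii) The uniform Voronoi bound \cite{FI}: let $\chi_1,\chi_2$ be primitive, and let $q$ be the product of their conductors. For $x\ge q^{1/2}$,
\begin{equation}\label{FI}
\sum_{n_1n_2\le x}\chi_1(n_1)\chi_2(n_2)=\operatorname*{Res}_{s=1}L(s,\chi_1)L(s,\chi_2)\frac{x^s}s+O(q^{1/3}x^{1/3+\eps}).
\end{equation}

\begin{lem}\label{moments} --- Let $\xi$ be a real primitive character of conductor $r$, and let $\frac12\le\sigma\le0.51$. Then
\begin{align}
\sums_{n\le N,\ (n,r)=1}\big|L\big(s,\xi\js\cdot n\big)\big|^2&\ll\big(N+\sqrt{rN|s|}\,\big)(rN|s|)^\eps,\label{m1}\\
\frac1T\int_{t\sim T}\sum_{a:\ d<2U}|L(s,a)|^2\,dt&\ll U^{1+\eps}\log^42T.\label{m2}
\end{align}
\end{lem}

\begin{proof}
The approximate functional equation reduces \eqref{m1} to sums over $\ell\ll(rN|s|)^{1/2+\eps}$, with coefficients $O(\ell^{-1/2})$ that are independent of $n$. Write $\ell$ as a power of $2$ times a square times an odd square-free number, and apply \eqref{HB} to the last factor.

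For $T\le U$, \eqref{m2} follows from \eqref{m1}. For $T>U$, the approximate functional equation has length $\sqrt{dT}\ll T$. The mean value theorem for Dirichlet polynomials then bounds the mean square of each term by $O(\log^42T)$.
\end{proof}

\section{Multiple Dirichlet series}

Consider the pairs $(k,\psi)$, where $k$ is a quadratic field and $\psi$ is an id\`ele class character of $k$ with $\psi^2=1$. Let $S(X)$ count the pairs with $D_k^2\,\Nm\mathfrak f(\psi)\le X$, where $\mathfrak f(\psi)$ is the finite conductor. Let $S^-(X)$ count those among them for which $k$ is real and $\psi$ is ramified at exactly one real place.

For $\psi\neq1$, the number $D_k^2\,\Nm\mathfrak f(\psi)$ is the absolute discriminant of the quartic field cut out by $\psi$. A dihedral field arises twice, a biquadratic field three times, and a cyclic field once. With the evident notation for the numbers of abelian fields, we get
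\begin{equation}\label{SN}
S(X)=2\cN(X)+3\cN_{V_4}(X)+\cN_{C_4}(X)+\cN_{C_2}(X^{1/2}),\qquad S^-(X)=2\cN^-(X).
\end{equation}
We treat both counts at once, and write $\Xi(s)=\sum(D_k^2\,\Nm\mathfrak f(\psi))^{-s}$ for the generating series of either.

For a prime $p$, let $k_p=\Q_p[x]/(x^2-a_1a_2)$. Let $D(k_p)$ be its discriminant, taken as a power of $p$, and let $n_p\in\{1,2\}$ be its number of factors. Define
\[
g_p(a_1,a_2;s)=D(k_p)^{-2s}\,2^{-n_p}\sum_\psi\psi(a_1)\,\Nm\mathfrak f(\psi)^{-s},
\]
where $\psi$ runs over the characters of $k_p^\times/k_p^{\times2}$. Define $g_\infty$ in terms of the signs of $(a_1,a_2)$ by
\begin{equation}\label{ginf}
\begin{array}{c|cccc}
&(+,+)&(-,-)&(+,-)&(-,+)\\ \hline
S&1&0&1/2&1/2\\
S^-&1/2&-1/2&0&0
\end{array}
\end{equation}
The product $g(\nu_1,\nu_2;s)=g_\infty g_2$ depends only on the types, and it is a polynomial in $2^{-s}$.

The next lemma is a form of the results of \cite{CDO1,Coh}. We derive it by Poisson summation, in the manner of \cite{Wri,FLN}, in order to have the factor at $2$ in the shape above.

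\begin{lem}\label{formula} --- For $\sigma>1$,
\begin{equation}\label{Xi}
\Xi(s)=\frac12\sum_{\substack{a_1\ne a_2\\(d_1,d_2)=1}}g(\nu_1,\nu_2;s)\,\frac{L(s,a_1)L(s,a_2)}{(d_1d_2)^{2s}\,\zeta^{(2)}(2s)\,L(2s,a_1a_2)}.
\end{equation}
\end{lem}

\begin{proof}
Fix $k$. The Hilbert symbols identify the restricted product of the groups $G_v=k_v^\times/k_v^{\times2}$ with its dual. The discrete cocompact subgroup $k^\times/k^{\times2}$ is its own annihilator, and it parametrizes the characters $\psi$. The self-dual measure on $G_v$ gives each point mass $|G_v|^{-1/2}=|2|_v^{1/2}/2$. By the product formula we may use mass $1/2$ at every place instead. Poisson summation gives
\[
\sum_\psi\Nm\mathfrak f(\psi)^{-s}=\sum_{\alpha\in k^\times/k^{\times2}}\ \prod_v\frac12\sum_{\psi_v}\psi_v(\alpha)\,\Nm\mathfrak f(\psi_v)^{-s}.
\]
For $S^-$, the sign condition is imposed on both sides. To justify the formula, first allow ramification at finitely many places only and then pass to the limit; as we now show, only finitely many $\alpha$ contribute.

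Twisting $\psi_v$ by the unramified quadratic character shows that the factor at a finite place $v$ vanishes if $v(\alpha)$ is odd. For $S$, the archimedean factor is $\frac12$ if $k$ is imaginary, and $\frac14(1+\operatorname{sgn}_1\alpha)(1+\operatorname{sgn}_2\alpha)$ if $k$ is real. For $S^-$ it is $\frac14(\operatorname{sgn}_1\alpha+\operatorname{sgn}_2\alpha)$. So every contributing $\alpha$ has norm $r^2$ with $r\in\Q$.

Choose the sign of $r$ so that $\operatorname{Tr}\alpha+2r\ne0$. The identity $\alpha(\operatorname{Tr}\alpha+2r)=(\alpha+r)^2$ shows that $\alpha\in\Q^\times k^{\times2}$. Thus $\alpha$ is represented by exactly two square-free integers $a_1,a_2$, and $k=\Q(\sqrt{a_1a_2})$. Therefore
\[
\Xi(s)=\frac12\sum_{a_1\ne a_2}g_\infty\prod_pg_p(a_1,a_2;s).
\]

Let $p$ be odd and put $x_i=\js{a_i}p$. At a place $v\mid p$, a unit $\alpha$ gives the factor $1+\js\alpha v\Nm v^{-s}$. Hence
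\[
g_p=\begin{cases}1+(x_1+x_2)p^{-s}+p^{-2s}&\text{if }p\nmid a_1a_2,\\ p^{-2s}\big(1+(x_1+x_2)p^{-s}\big)&\text{if $p$ divides exactly one of }a_1,a_2,\\0&\text{if $p$ divides both.}\end{cases}
\]
These are the Euler factors in \eqref{Xi}.
\end{proof}

From now on $m$ and $h$ denote coprime odd square-free positive integers. The twisted sums that we need are
\[
Z^\nu_{m,h}(s;U)=\sum_{\substack{a\ \text{of type}\ \nu\\ h\mid d}}V(d/U)\,\js am\,L(s,a)\,d^{-2s}.
\]
We drop the indices when they play no role.

\section{Poles of multiple Dirichlet series and their residues}\label{poles}

For $\Re(z)>0$ put $F_{m,h}(z)=\zeta^{(2)}(2z)B_{m,h}(z)$, where
\[
B_{m,h}(z)=\frac{m^{-z}}{\pi^2h}\prod_{p\mid m}\frac p{p+1}\prod_{p\mid h}\frac{p(1-p^{-2z})}{p+1}\prod_{p\nmid2mh}\Big(1-\frac{p^{-2z}}{p+1}\Big).
\]
We have $B_{m,h}(z)\ll m^{-\Re(z)}h^{-1+\eps}$ for $\Re(z)\ge\eps$. Define
\[
M^\nu_{m,h}(s;U)=\tilde V(1-2s)U^{1-2s}F_{m,h}(s)+\gamma_\nu(s)\tilde V(\tfrac32-3s)U^{3/2-3s}F_{m,h}(1-s),
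\]
and put $R=Z-M$. The poles of the two terms at $s=\frac12$ cancel, so $M$ and $R$ are holomorphic on $\cS$. With $\beta(\sigma)=\max(1-2\sigma,\frac32-3\sigma)$, we have on $\cS$
\begin{equation}\label{Mbound}
M\ll m^{-0.49}h^{-0.99}\,U^{\beta(\sigma)}|s|^{-A}\big(1+|s-\tfrac12|^{-1}\big).
\end{equation}

\begin{prop}\label{first} --- For $s\in\cS$ and $\vartheta=\max(0,\frac12-\sigma)$, we have
\[
R^\nu_{m,h}(s;U)\ll m^{1/4}h^{-1/2}\big\{(|s|/U)^{1/4}+(|s|/U)^{3/8}\big\}(U|s|)^{3\vartheta}(mhU|s|)^\eps.
\]
\end{prop}

\begin{proof}
If $U=1$, only $d=1$ occurs. The claim then follows from the convexity bound, from \eqref{Mbound}, and from the maximum principle near $s=\frac12$.

Let $U\ge2$. By continuity we may assume $s\ne\frac12$. Insert \eqref{afe}, expand $L(z,a)=\sum_n\js an n^{-z}$, and put $y=(5s-z)/2$. The sum over $a$ becomes
\[
\frac1{2\pi i}\int_{\Re(w)=2}\tilde V(w-y)U^{w-y}\mathscr D_n(w)\,dw,\qquad\mathscr D_n(w)=\sum_{a\ \text{of type}\ \nu,\ h\mid d}\js a{mn}d^{-w}.
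\]
Detect the class of $d$ by the four characters $\xi$ modulo $8$. This writes $\mathscr D_n(w)$ as a combination, with coefficients $O(|h^{-w}|)$, of the products
\[
\prod_{p\nmid2h}\big(1+\xi(p)\js p{mn}p^{-w}\big).
\]
Up to Euler factors at $p\mid2hmn$, such a product equals $L(w,\xi_n)/\zeta(2w)$, where $\xi_n$ is the primitive character inducing $\xi\js\cdot{mn}$.

Move the contour to $\Re(w)=\frac12+\eps$. We cross a pole only if $n=m\ell^2$ with $(\ell,2h)=1$. It lies at $w=1$, and the residue of $\mathscr D_n$ there is
\[
\frac1{\pi^2h}\prod_{p\mid hm\ell}\frac p{p+1}.
\]
Multiplying by $n^{-z}$ and summing over $\ell$ gives $F_{m,h}(z)$.

\emph{The residues.} They contribute
\[
\sum_{s'}\frac1{2\pi i}\int_{\Re(z)=2}\mathscr M(z)\frac{e^{u^2}}u\,dz,\qquad\mathscr M(z)=\frac{\Gamma_\nu(z)}{\Gamma_\nu(s)}\tilde V(1-y)U^{1-y}F_{m,h}(z).
\]
Move to $\Re(z)=\eps$. The poles at $u=0$ give $\mathscr M(s)+\mathscr M(1-s)=M$. The two residues at $z=\frac12$ cancel, because they occur at opposite values of $u$ and $e^{u^2}/u$ is odd. On the new line, $\Im(y)+\Im(u)/2$ equals $2t$ or $3t$. By \eqref{stirling} and the decay of $\tilde V$, the integral over this line is $O(h^{-1+\eps}U^{-1/4+3\vartheta+\eps}|s|^{-A})$, which is acceptable.

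\emph{The line $\Re(w)=\frac12+\eps$.} Write $n=n_0n_1n_2^2$, with $n_0n_1$ square-free, $n_1\mid m$ and $(n_0,m)=1$. Cauchy's inequality and \eqref{m1}, applied to the sum over $n_0$ with $r\le8m$, give
\[
\sum_{n\le N,\ n\ \mathrm{odd}}|L(w,\xi_n)|\ll\big(N+N^{3/4}(m|w|)^{1/4}\big)(mN|w|)^\eps.
\]
Put $N_0=\sqrt{U|s|}$ and $x=\Re(z)$. By \eqref{stirling}, the $n$-th term carries the weight $h^{-1/2}U^{1/2-2\sigma}N_0^{x-\sigma}n^{-x}$, up to $(mhnU)^\eps$ and factors that decay rapidly in $u$ and $w-y$. For $n\le N_0$ move to $x=\frac23$, and for $n>N_0$ keep $x=2$. The total is
\[
\ll h^{-1/2}U^{1/2-2\sigma}N_0^{-\sigma}\big(N_0+N_0^{3/4}(m|s|)^{1/4}\big)(mhU|s|)^\eps,
\]
which is within the stated bound.
\end{proof}

In particular, on $\cS$,
\begin{equation}\label{Rbound}
R\ll m^{0.26}h^{-0.49}U^{-1/5}|s|.
\end{equation}
So $\mathbf R=\sum_UR(s;U)$ is holomorphic on $\cS$. For $\sigma>\frac12$, summing two geometric series gives
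\[
\mathbf M^\nu_{m,h}(s):=\sum_UM(s;U)=-2^{2s-1}\tilde\phi(1-2s)F_{m,h}(s)-2^{3s-3/2}\tilde\phi(\tfrac32-3s)\gamma_\nu(s)F_{m,h}(1-s).
\]
This continues to $\cS$, with its only pole at $s=\frac12$. Away from that point it is $O(m^{-0.49}h^{-0.99}|s|^{-A})$.

Put $s=\frac12+x$ and $B=B_{m,h}(\frac12)$, and let $x\to0$. Since $\zeta^{(2)}(1+2x)\sim1/(4x)$, we obtain
\begin{equation}\label{L1}
\mathbf M^\nu_{m,h}\sim\frac B{8x^2}-\frac B{12x^2}=\frac B{24x^2}.
\end{equation}
Let $\nu^+$ and $\nu^-$ be the positive and the negative type with a given $2$-adic class. As $\frac{\Gamma'}\Gamma(\frac34)-\frac{\Gamma'}\Gamma(\frac14)=\pi$, we have $\gamma_{\nu^+}(s)-\gamma_{\nu^-}(s)\sim\pi x$. Hence
\begin{equation}\label{L2}
\mathbf M^{\nu^+}_{m,h}-\mathbf M^{\nu^-}_{m,h}\sim-\frac{\pi B}{12x}.
\end{equation}

\section{Sieving}\label{sieve}

Let $\Xi_{U_1,U_2}(s)$ be the sum \eqref{Xi} with the weight $V(d_1/U_1)V(d_2/U_2)$ inserted. A comparison of Euler factors shows that, for $\sigma>\frac12$,
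\[
\frac{\mathbf 1_{(d_1,d_2)=1}}{L(2s,a_1a_2)}=\sum_{m,h}\frac{\mu(mh)}{m^{2s}}\js{a_1}m\js{a_2}m\,\mathbf 1_{h\mid d_1}\mathbf 1_{h\mid d_2}.
\]
For two families $G=(G^\nu_{m,h})$ and $H=(H^\nu_{m,h})$, write
\[
\langle G,H\rangle=\frac1{2\zeta^{(2)}(2s)}\sum_{\nu_1,\nu_2}g(\nu_1,\nu_2;s)\sum_{m,h}\frac{\mu(mh)}{m^{2s}}\,G^{\nu_1}_{m,h}H^{\nu_2}_{m,h}.
\]
If $U_1U_2>1$, the condition $a_1\ne a_2$ follows from $(d_1,d_2)=1$. With $Z_i=Z(s;U_i)$, and similarly for $M_i$ and $R_i$, we therefore have for $\frac12<\sigma\le0.51$
\begin{equation}\label{split}
\Xi_{U_1,U_2}=\langle Z_1,Z_2\rangle=\Pi_{U_1,U_2}+\langle R_1,R_2\rangle,
\end{equation}
where
\[
\Pi_{U_1,U_2}=\langle M_1,M_2\rangle+\langle M_1,R_2\rangle+\langle R_1,M_2\rangle.
\]
We define $\Pi_{1,1}$ by the same formula.

By \eqref{Mbound} and \eqref{Rbound}, the terms of the sums defining $\Pi_{U_1,U_2}$ decay like $m^{-1.21}h^{-1.48}$ throughout $\cS$. Hence $\zeta^{(2)}(2s)\Pi_{U_1,U_2}(s)$ is holomorphic on $\cS$, and
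\begin{equation}\label{Pibound}
\zeta^{(2)}(2s)\,\Pi_{U_1,U_2}(s)\ll(U_1U_2)^{\beta(\sigma)}|s|^{-A}\big(1+|s-\tfrac12|^{-1}\big)^2.
\end{equation}

\begin{prop}\label{polar} --- For $\frac12<\sigma\le0.51$ put $\Pi=\sum_{U_1,U_2}\Pi_{U_1,U_2}$. Then $\zeta^{(2)}(2s)\Pi(s)$ continues meromorphically to $\cS$. Its only pole is at $s=\frac12$, and it is $O(|s|^{-A})$ away from that point. As $x\to0$,
\[
\Pi(\tfrac12+x)\sim\frac{23\,\SG}{2880\,x^3}\quad\text{for }S,\qquad\qquad\Pi(\tfrac12+x)\sim-\frac{23\pi\,\SG}{2880\,x^2}\quad\text{for }S^-.
\]
\end{prop}

\begin{proof}
We have $\Pi=\langle\mathbf M,\mathbf M\rangle+\langle\mathbf M,\mathbf R\rangle+\langle\mathbf R,\mathbf M\rangle$, and the sums over $m,h$ converge as before. This gives the continuation and the bound.

Since $1/(2\zeta^{(2)}(2s))\sim2x$, the two mixed terms have at most simple poles. For the first term we need
\begin{align*}
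\sum_{m,h}\frac{\mu(mh)}mB_{m,h}(\tfrac12)^2&=\frac1{\pi^4}\prod_{p>2}\frac{(p^2+p-1)^2-p^2-(p-1)^2}{p^2(p+1)^2}\\
&=\frac1{\pi^4}\prod_{p>2}\frac{(1+3/p)(1-1/p)^3}{(1-p^{-2})^2}=\frac1{64}\cdot\frac{16}5\,\SG=\frac\SG{20}.
\end{align*}
By Lemma \ref{mass}, the values of $g_2$ at $s=\frac12$ add up to $23$ over all pairs of $2$-adic classes.

For $S$, the values of $g_\infty$ add up to $2$. By \eqref{L1},
\[
\Pi\sim2x\cdot46\cdot\frac1{576x^4}\cdot\frac\SG{20}.
\]
For $S^-$, the table \eqref{ginf} produces $\frac12\big(\mathbf M^{\nu_1^+}\mathbf M^{\nu_2^+}-\mathbf M^{\nu_1^-}\mathbf M^{\nu_2^-}\big)$. By \eqref{L1} and \eqref{L2} this is $\sim-\pi B^2/(288x^3)$. Hence
\[
\Pi\sim-2x\cdot23\cdot\frac\pi{288x^3}\cdot\frac\SG{20}.\qedhere
\]
\end{proof}

\section{Estimates}

It remains to bound $\langle R_1,R_2\rangle$. Proposition \ref{first} saves nothing once $|s|$ reaches $U$. The following lemma covers that range.

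\begin{lem}\label{bilinear} --- Let $\kappa\in\{2,-3\}$, $U\ge2$, $T\ge U^{15/16}$ and $N\ge1$. Let $I\subset[N,2N]$ be an interval, and let $|\alpha_d|\le1$. With $\rho=\max(1,N/\sqrt{UT})$, we have
\[
J:=\frac1{U^2NT}\int_{-2T}^{2T}\Big|\sum_{\substack{a\ \text{of type}\ \nu\\U/2<d<2U}}\alpha_d\sum_{\substack{n\in I\\n\ \mathrm{odd}}}\js an(d^\kappa n)^{-it}\Big|^2dt\ll\rho\,U^{-1/32}.
\]
\end{lem}

\begin{proof}
Let $1\le H\le U$. Cut the range of $d$ into $O(U/H)$ intervals of length at most $H$, and apply Cauchy's inequality. Then majorize the range of integration by a multiple of $\big(\sin(t/2T)/(t/2T)\big)^2$. With $\Lambda(x)=\max(0,1-|x|)$ and $\lambda=(d/d')^\kappa$, this gives
\[
J\ll\frac1{UHN}\sum_{|d-d'|\le H}|G(d,d')|,\qquad G(d,d')=\sum_{\substack{n,n'\in I\\ n,n'\ \mathrm{odd}}}\js{cd}n\js{cd'}{n'}\Lambda\Big(T\log\frac{\lambda n}{n'}\Big).
\]
Put $j=|d-d'|$ and $n'=n+\ell$. Then $|\lambda-1|\asymp j/U$, and the non-zero terms of $G$ satisfy
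\begin{equation}\label{near}
|\ell-(\lambda-1)n|\ll N/T.
\end{equation}
In particular $G(d,d)\ll N(1+N/T)$. For $j\ge1$ we give two bounds.

\emph{Counting.} The value $\ell=0$ occurs only if $j\ll U/T$, so it contributes $O(NU/(Tj))$. There are $O(Nj/U+N/T)$ other values of $\ell$. By \eqref{near}, each allows $O(\min(N,1+NU/(Tj)))$ values of $n$. Thus
\[
G(d,d')\ll\frac{NU}{Tj}+\frac{N^2}T+\frac{Nj}U.
\]
Taking $H=U^{1/2}$ and using $U/T\le U^{1/16}$, we obtain
\begin{equation}\label{J1}
J\ll N/T+U^{-1/4}.
\end{equation}

\emph{Cancellation.} Fix $\ell$, put $f=(d,d')$, and restrict $n$ to a class $n=b+8fv$. As $d$ and $d'$ are odd and square-free, the numbers $d/f$, $d'/f$ and $8f$ are pairwise coprime. Quadratic reciprocity and the Chinese remainder theorem give
\[
\js{cd}n\js{cd'}{n+\ell}=\epsilon_0\Big(\frac n{d/f}\Big)\Big(\frac{n+\ell}{d'/f}\Big)=\epsilon_1\Big(\frac{v+b'}{dd'/f^2}\Big),
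\]
where $\epsilon_0,\epsilon_1\in\{0,\pm1\}$ and $b'$ do not depend on $v$. The last symbol is a primitive character whose modulus lies in $(1,4U^2]$.

The argument of $\Lambda$ is monotonic in $n$, so this weight has total variation at most $2$. Burgess's bound and partial summation now yield
\[
G(d,d')\ll(NH/U+N/T+1)\,f\,N^{1/2}U^{3/8+\eps}.
\]
Since $f=(d,j)$ and $\sum_{d<2U}(d,j)\ll U\tau(j)$, it follows that
\begin{equation}\label{J2}
J\ll\frac1H\Big(1+\frac NT\Big)+\Big(\frac{NH}U+\frac NT+1\Big)N^{-1/2}U^{3/8+\eps}.
\end{equation}

\emph{Conclusion.} Put $N_1=N/\rho=\min(N,\sqrt{UT})$. If $N_1\le TU^{-1/32}$, then \eqref{J1} proves the lemma. Otherwise $T<U^{17/16}$, and so
\[
U^{29/32}<N_1\le U^{33/32},\qquad N_1/T\le U^{1/32}.
\]
Take $H=U^{1/16}$ in \eqref{J2}. Each term there is at most $\rho$ times its value at $N=N_1$. Hence $J\ll\rho\,(U^{-1/32}+U^{-3/64+\eps})$.
\end{proof}

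\begin{prop}\label{meansq} --- Let $\frac12\le\sigma\le0.51$, $U\ge2$ and $T\ge U^{15/16}$. Uniformly in $m$ and $h$,
\[
\frac1T\int_{t\sim T}|Z^\nu_{m,h}(s;U)|^2dt\ll U^{-1/32}\log^42T.
\]
\end{prop}

\begin{proof}
Insert \eqref{afe}, expand $L(z,a)$, and split $n$ into ranges $[N,2N)$ with $N$ a power of $2$. Put $N_0=\sqrt{UT}$. Integrate on $\Re(z)=x$, where $x=\sigma+1/\log2T$ if $N\le N_0$, and $x=2$ otherwise.

For fixed $u$, the factor $d^{-(5s-z)/2}n^{-z}$ depends on $t$ through $(d^2n)^{-it}$ if $s'=s$, and through $(d^{-3}n)^{it}$ if $s'=1-s$. The remaining factors in $d$, including $\js am$ and the condition $h\mid d$, go into $\alpha_d$. The remaining power of $n$ is removed by partial summation, at the cost of a factor $1+|u|$. The gamma factors do not involve $d$ or $n$, and we bound them by \eqref{stirling}.

By Minkowski's inequality and Lemma \ref{bilinear}, the range $[N,2N)$ contributes to the root mean square
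\[
\ll(\log2T)\,N_0^{x-\sigma}N^{1/2-x}\rho^{1/2}\,U^{-1/64}.
\]
This is $O(U^{-1/64}\log2T)$ for $N\le N_0$, and $O((N_0/N)U^{-1/64}\log2T)$ for $N>N_0$. Summing over $N$ completes the proof.
\end{proof}

Let $X$ be large, and put $\sigma_X=\frac12+1/\log X$.

\begin{prop}\label{remainder} --- For $\sigma=\sigma_X$, $1\le T\le2X$ and all $U$,
\[
\frac1T\int_{t\sim T}\sum_{m,h}m^{-2\sigma}|R^\nu_{m,h}(s;U)|^2\,dt\ll U^{-1/70}\log^5X.
\]
\end{prop}

\begin{proof}
Put $Y=U^{1/64}$.

\emph{Terms with $mh\ge Y$.} We bound $M$ and $Z$ separately. By \eqref{Mbound}, the contribution of $M$ is $O(Y^{-0.97}\log^2X)$.

The sum $Z$ vanishes unless $h<2U$. Write $d=hd'$, so that $\js am=\js{ch}m\js{d'}m$. For $W$ a power of $2$, \eqref{HB} gives
\[
\sum_{W\le m<2W}m^{-2\sigma}|Z_{m,h}|^2\ll U^\eps\,W^{1-2\sigma}\Big(\frac1U+\frac1{Wh}\Big)\frac1U\sum_{a:\ d<2U,\ h\mid d}|L(s,a)|^2.
\]
Only the ranges with $2Wh>Y$ matter. The sum over $h$ costs a factor $\tau(d)\ll U^\eps$, and $\sum_WW^{1-2\sigma}\ll\log X$. By \eqref{m2}, the contribution of $Z$ is $O(U^\eps Y^{-1}\log^5X)$.

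\emph{Terms with $mh<Y$.} These occur only for $U\ge2$. If $T\le U^{15/16}$, Proposition \ref{first} bounds their contribution by $O(Y^{1/2}U^{-1/32+\eps})$. If $T>U^{15/16}$, we use Proposition \ref{meansq} for $Z$ and \eqref{Mbound} for $M$. As $\sum_{mh<Y}m^{-1}\ll Y$, the contribution is $O(YU^{-1/32}\log^4X)$.

Each of these bounds is $O(U^{-1/70}\log^5X)$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

In this section $S$ stands for either of the two counts. Choose parameters $2\le Q\le X^{1/50}$ and $1\le K\le X^{1/25}$. The series $\Xi_{U_1,U_2}$ with $U_1U_2>X$ do not contribute to $S(X)$. So $S(X)=S_1+S_2$, where $S_1$ comes from $U_1U_2\le Q$ and $S_2$ comes from $Q<U_1U_2\le X$.

Each summand of \eqref{Xi} has at most a simple pole at $s=1$, with residue $O((d_1d_2)^{-2+\eps})$. Let $C_0$ be the sum of all these residues, including the factor $\frac12$. Let $C_1$ and $C_2$ be the weighted parts of $C_0$ that belong to $S_1$ and $S_2$. Then $C_1+C_2=C_0+O(X^{-1+\eps})$.

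{\bf Small conductors.} Fix a pair in \eqref{Xi} with $d_1d_2\le4Q$. Put $q=d_1d_2$ and $y=X/q^2$, and write
\[
g(\nu_1,\nu_2;s)L(s,a_1)L(s,a_2)=\sum_nr(n)n^{-s},\qquad\frac1{\zeta^{(2)}(w)L(w,a_1a_2)}=\sum_nb(n)n^{-w}.
\]
Both $r(n)$ and $b(n)$ are $O(\tau(n))$. Let $\varrho\ll\log2q$ be the residue of the first series at $s=1$, and put $\Delta(x)=\sum_{n\le x}r(n)-\varrho x$.

The first series is a product of two primitive $L$-functions and a polynomial in $2^{-s}$ taken from a fixed finite set. So \eqref{FI}, together with the trivial bound for $x\ll q^{1/2}$, gives $\Delta(x)\ll(qx)^{3/8}$ for $x\ge1$.

Apart from its weight, which lies in $[0,\frac12]$, the pair contributes
\[
\varrho\,y\sum_{\ell\ge1}\frac{b(\ell)}{\ell^2}+\sum_{\ell\ge1}b(\ell)\Delta(y/\ell^2).
\]
The first term is $X$ times the residue at $s=1$. We split the second at $\ell_0=y^{1/2}/K$, and note that $\ell_0\ge X^{0.43}$. The terms with $\ell\le\ell_0$ give $O(q^{3/8}y^{1/2}K^{-1/4}\log X)$.

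Let $E_1$ be such that $|\sum_{\ell\le x}b(\ell)|\le E_1x$ for all $x\ge X^{0.43}$ and all pairs under consideration. The remaining terms equal
\[
\sum_{n<K^2}r(n)\sum_{\ell_0<\ell\le\sqrt{y/n}}b(\ell)\;-\;\varrho\,y\sum_{\ell>\ell_0}\frac{b(\ell)}{\ell^2}\ \ll\ y^{1/2}KE_1\log X.
\]
Summing over the pairs, we find
\begin{equation}\label{S1}
S_1=C_1X+O\big(X^{1/2}(Q^{3/8}K^{-1/4}+KE_1)\log^3X\big).
\end{equation}

{\bf Large conductors.} Let $\Xi_2$ be the sum of $\Xi_{U_1,U_2}$ over $Q<U_1U_2\le X$. Its Dirichlet coefficients are $O(n^\eps)$. Apply Perron's formula, truncated at height $X$, and move the contour to $\sigma_X$. On the horizontal segments, the convexity bound gives $\Xi_2(s)\ll X^{1/4+\max(1-\sigma,0)+\eps}$. Hence
\[
S_2=C_2X+\frac1{2\pi i}\int_{\sigma_X-iX}^{\sigma_X+iX}\Xi_2(s)\frac{X^s}s\,ds+O(X^{1/4+\eps}).
\]

Now insert \eqref{split}. On this line $1/\zeta^{(2)}(2s)\ll\log X$. Apply Cauchy's inequality in $(m,h,t)$ and Proposition \ref{remainder} on each dyadic range of $t$. The terms $\langle R_1,R_2\rangle$ then contribute
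\[
\ll X^{1/2}\log^7X\sum_{U_1U_2>Q}(U_1U_2)^{-1/140}\ll X^{1/2}Q^{-1/140}\log^8X.
\]

By \eqref{Pibound}, the integral of the other terms may be extended to the whole line at a cost of $O(1)$. Their sum is
\[
\Big(\Pi-\sum_{U_1U_2\le Q}\Pi_{U_1,U_2}\Big)-\sum_{U_1U_2>X}\Pi_{U_1,U_2}.
\]
For the last sum, move the line to $\sigma=0.51$. There $\beta(\sigma)=-0.02$, so its contribution is $O(X^{0.49}\log X)$.

For the expression in parentheses, move the line to a contour $\mathscr C\subset\cS$ that passes to the left of $s=\frac12$, stays at a distance $\gg1$ from that point, and has no zero of $\zeta(2s)$ on it or to its right. Each $\Pi_{U_1,U_2}$ is holomorphic at $s=\frac12$, so we pick up only
\begin{equation}\label{P0}
\operatorname*{Res}_{s=1/2}\ \Pi(s)\frac{X^s}s=X^{1/2}P_0(\log X).
\end{equation}
The polynomial $P_0$ does not depend on $Q$. By Proposition \ref{polar} and \eqref{Pibound}, the integral over $\mathscr C$ is $O(X^{1/2}Q^{0.04}E_2)$, where
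\[
E_2=\int_{\mathscr C}X^{\sigma-1/2}|s|^{-3}|\zeta(2s)|^{-1}|ds|.
\]
Combining these estimates with \eqref{S1}, we obtain
\begin{equation}\label{master}
S(X)=C_0X+X^{1/2}P_0(\log X)+O\Big(X^{1/2}\big(Q^{-1/140}+Q^{3/8}K^{-1/4}+KE_1+Q^{0.04}E_2\big)\log^8X\Big).
\end{equation}

{\bf Conclusion.} Take $Q=(\log X)^{140(A+8)}$ and $K=\exp((\log X)^{1/3})$. Let $\mathscr C$ be the curve $\sigma=\frac12-\eta/\log(2+|t|)$, with $\eta>0$ small. The classical zero-free region gives $E_2\ll\exp(-\eta'\sqrt{\log X})$ for some $\eta'>0$.

The function $b$ is the convolution of two twists of $\mu$ by characters of modulus $O(Q)$. So the Siegel--Walfisz theorem and the hyperbola method give a bound of the same shape for $E_1$. The error in \eqref{master} is therefore $O(X^{1/2}(\log X)^{-A})$.

For $S^-$, Proposition \ref{polar} shows that $P_0$ is linear, with leading coefficient $-23\pi\SG/1440$. As $S^-=2\cN^-$, this proves Theorem \ref{B}.

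For $S$, the polynomial $P_0$ is quadratic, with leading coefficient $23\SG/2880$. By \eqref{SN} and Lemma \ref{abelian}, the coefficient of $X^{1/2}\log^2X$ in $\cN(X)$ is
\[
\frac12\Big(\frac{23}{2880}-3\cdot\frac{23}{960}\Big)\SG=-\frac{23}{720}\,\SG.
\]
This proves Theorem \ref{A}. In both cases $C_0/2$ is necessarily the known leading constant. \qed

\section{Proof of Theorem \ref{C}}

Suppose that no Dirichlet $L$-function vanishes for $\Re(w)>7/8$. By the usual Borel--Carath\'eodory and three circles argument, $1/L(w,\chi)\ll(q|w|)^\eps$ for $\Re(w)\ge7/8+\eps$ and $\chi$ of modulus $q$. Perron's formula then gives $\sum_{\ell\le x}b(\ell)\ll Q^\eps x^{7/8+\eps}$. So we may take $E_1\ll X^{-0.05}$. With $\mathscr C$ the line $\sigma=0.49$, we have $E_2\ll X^{-0.01}$.

Choose $Q=X^{1/50}$ and $K=X^{1/25}$. The four terms in the error of \eqref{master} are
\[
\ll X^{-1/7000},\qquad X^{-1/400},\qquad X^{-1/100},\qquad X^{-0.009}.
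\]
The errors in Lemma \ref{abelian} are smaller than the resulting bound, and the theorem follows. \qed

\appendix
\section{Appendix}\label{appA}

The following $2$-adic sum was used in Proposition \ref{polar}.

\begin{lem}\label{mass} --- We have $\sum g_2(a_1,a_2;\frac12)=23$, where $a_1$ and $a_2$ run over $\Q_2^\times/\Q_2^{\times2}$.
\end{lem}

\begin{proof}
Fix the class of $a_1a_2$. This fixes $k_2$ and its quadratic character $\eta'$. Summing over $a_1$ removes the $\psi$ that are non-trivial on $\Q_2^\times$, and multiplies the others by $8$.

The surviving $\psi$ are the characters $\eta\circ\Nm$, where $\eta$ is one of the eight characters of $\Q_2^\times/\Q_2^{\times2}$. This is clear if $k_2$ is split, and then each $\psi$ arises once. If $k_2$ is a field, the image of $\Q_2^\times$ in $k_2^\times/k_2^{\times2}$ has index $4$. The characters $\eta\circ\Nm$ give the four characters of the quotient, each twice. In both cases, then, $2^{-n_2}\sum_\psi=\frac14\sum_\eta$.

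Write $f$ for the conductor. We have $D(k_2)=f(\eta')$ and $D(k_2)\,\Nm\mathfrak f(\eta\circ\Nm)=f(\eta)f(\eta\eta')$. So the sum in question is
\[
2\sum_{\eta,\eta'}\big(f(\eta)f(\eta')f(\eta\eta')\big)^{-1/2}.
\]
Conductors depend only on the restriction to the units. There are four such restrictions, with conductors $1,4,8,8$, and each comes from two characters. The sum is therefore $8\big(1+\frac34+\frac68+\frac6{16}\big)=23$.
\end{proof}

\section{Appendix}\label{appB}

The counts of abelian fields in \eqref{SN} are well known \cite{Bai,Wri,CDO2}. We recall the argument, in order to have the error terms.

\begin{lem}\label{abelian} --- Up to errors $O(X^{1/3+\eps})$, the functions $\cN_{C_2}(X^{1/2})$ and $\cN_{C_4}(X)$ are constant multiples of $X^{1/2}$, and $\cN_{V_4}(X)=X^{1/2}P_1(\log X)$. Here $P_1$ is quadratic, with leading coefficient $23\SG/960$.
\end{lem}

\begin{proof}
The quadratic case is classical. Next, count the primitive Dirichlet characters with $\chi^4=1$ by the size of $f(\chi)^2f(\chi^2)$. The counting function is $2\cN_{C_4}(X)+\cN_{C_2}(X^{1/2})+1$. Its generating series is $\zeta(2s)$ times a Dirichlet series that converges absolutely for $\sigma>\frac13$. This settles the cyclic case.

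Finally, count the pairs of real primitive characters by the size of $f(\chi)f(\chi')f(\chi\chi')$. The counting function is $6\cN_{V_4}(X)+3\cN_{C_2}(X^{1/2})+1$, and the generating series is
\[
\big(1+3\cdot2^{-4s}+6\cdot2^{-6s}+6\cdot2^{-8s}\big)\prod_{p>2}\big(1+3p^{-2s}\big)=\zeta(2s)^3H(s).
\]
The series $H$ converges absolutely for $\sigma>\frac14$, and $H(\frac12)=23\SG/20$. The error term $O(x^{1/2+\eps})$ in the ternary divisor problem now gives the claim, with leading coefficient $H(\frac12)/48$.
\end{proof}

\end{document}
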